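\documentclass[11pt,letterpaper]{amsart}
\usepackage{times,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HFD}{H_{\mathrm{FD}}}
\newcommand{\Ob}{{\mathcal O}}
\DeclareMathOperator{\Span}{Span}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}{Question}

\title[Virtual indicability and quasi-isometries]{Virtual indicability and quasi-isometries of nilpotent-by-abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every infinite finitely generated solvable group has a finite index subgroup which maps onto $\Z$. Does every group quasi-isometric to it have such a subgroup? Shalom proved this for polycyclic groups by means of his property $\HFD$, which fails already for $\Z\wr\Z$. We give a positive answer for all metabelian groups and for all solvable linear groups of characteristic $0$. In particular, no infinite torsion group and no infinite simple group is quasi-isometric to one of them. The proof adapts the cautiousness and $\Delta$-restriction arguments of Erschler and Frisch, and applies both to one path, observed through two random quasi-isometries.
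\end{abstract}

\maketitle

\section{Introduction and statement of main results}

By Gromov's theorem \cite{gromov}, a group quasi-isometric to a nilpotent group is virtually nilpotent. By an example of Erschler \cite{dyubina}, a group quasi-isometric to a solvable group, and even to $\Z\wr\Z$, need not be virtually solvable. One can still ask whether the first step of solvability is visible in the geometry. Call a group \emph{virtually indicable} if one of its finite index subgroups maps onto $\Z$. Is every group quasi-isometric to an infinite finitely generated solvable group virtually indicable? Shalom \cite{shalom} answered this for polycyclic groups. As far as we know, the answer was unknown even for $\Z\wr\Z$. We settle the problem for two classical classes of solvable groups, with no assumption of finite rank or finite presentation.

\begin{thmA}
Let $G$ be an infinite finitely generated group. Suppose that a finite index subgroup $G_0$ fits into an exact sequence $1\to U\to G_0\to \Z^m\to 1$, where $U$ is either abelian or torsion-free nilpotent. Then every finitely generated group quasi-isometric to $G$ is virtually indicable.
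\end{thmA}

\begin{corB}
Let $G$ be an infinite finitely generated group which is metabelian, or which is amenable and linear over a field of characteristic $0$. Then every finitely generated group quasi-isometric to $G$ is virtually indicable. In particular, it is neither a torsion group nor a simple group.
\end{corB}

\subsection{Earlier results}

A group has Shalom's property $\HFD$ if each of its unitary representations with non-zero reduced first cohomology has a non-zero finite-dimensional subrepresentation. Among infinite amenable groups this property is a quasi-isometry invariant, and it implies virtual indicability \cite{shalom}. It holds for polycyclic groups and for $\Z/p\Z\wr\Z$ \cite{shalom}. It also holds for solvable groups of finite Pr\"ufer rank (Cornulier and Tessera \cite{CT}), for groups with a cautious simple random walk (Erschler and Ozawa \cite{EO}), and for amenable groups of finite Assouad--Nagata dimension (Erschler and Mitrofanov \cite{EM}).

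However, $\HFD$ fails for $\Z\wr\Z$ \cite{shalom}. Brieussel and Zheng \cite{BZ} showed that it fails for $\Z/2\Z\wr\Z^d$, $d\ge3$, and for every wreath product of two infinite finitely generated amenable groups. So Theorem A cannot be obtained in this way.

For particular families, geometric methods give much finer information about quasi-isometries. See Farb and Mosher \cite{FM} for finitely presented abelian-by-cyclic groups, Eskin, Fisher and Whyte \cite{EFW} for Sol and lamplighters over $\Z$, and \cite{GT,BGT} for certain wreath products over one-ended groups. A recent preprint \cite{openai} announces the quasi-isometric rigidity of virtually polycyclic groups. In the generality of Theorem A the conclusion cannot be strengthened to virtual solvability, by \cite{dyubina}. Nor can $\Z$ be replaced by $\Z^m$, see Example \ref{ex:dihedral}.

\subsection{Two heights}

We call the projection $\rho:G\to\Z^m$ the \emph{height}. A random quasi-isometry $\varphi:G\to G$ provides a second height $\rho\circ\varphi$. We say that the heights are \emph{independent} if, along the simple random walk, the pair $(\rho,\rho\circ\varphi)$ scales to a non-degenerate Brownian motion in $\R^{2m}$ (Definition \ref{def:indep}). Theorem A follows from the two claims below.

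\begin{thmC}[= Theorems \ref{thm:exist} and \ref{thm:nonexist}]
Let $1\to U\to G\to\Z^m\to1$ be exact, where $G$ is finitely generated and $m\ge1$.
\begin{enumerate}
\item If $G$ is amenable and quasi-isometric to a group which is not virtually indicable, then $G$ admits a stationary map with independent heights.
\item If $G$ has exponential growth and $U$ is abelian or torsion-free nilpotent, then $G$ admits no such map.
\end{enumerate}
\end{thmC}

The idea for (2) comes from the work of Erschler and Frisch on Poisson boundaries of extensions. Their cautiousness criterion \cite[Section 8]{EF} exploits the fact that paths whose height stays in a small ball have few endpoints. Their $\Delta$-restriction entropy \cite[Section 4]{EF}, which develops an argument of \cite{erschler}, produces many endpoints: one freezes all increments except some which vary inside an abelian normal subgroup.

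We apply the upper bound to the second height and the lower bound to the first. Independence allows a path to travel through a box of size $Lr$ in the first height, while the second height stays of order $r$. This has a fixed cost in probability for each trip, and we arrange that each trip gains more than it costs. For large $L$ the two counts of endpoints are incompatible.

Claim (1) uses Shalom's transfer of reduced cohomology along a coupling \cite{shalom}. It also uses weak mixing to decorrelate harmonic cocycles, as in \cite{ozawa,EO}. The principle that quasi-isometries of solvable groups should respect a height is central in \cite{FM,EFW}; we need only a weak statistical form of it.

We do not solve the problem for arbitrary solvable groups. The first case we leave open is the following.

\begin{question}
Does Theorem A hold for every nilpotent $U$, and in particular for amenable linear groups of positive characteristic?
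\end{question}

\section{Definitions, notations and basic facts}

Throughout, $G$ is finitely generated, $\rho:G\to\Z^m$ is a surjective homomorphism, $m\ge 1$, and $U=\ker\rho$. Vectors are measured in the maximum norm, and $B_r=\{a\in\Z^m:|a|\le r\}$. The parameters $r,K,L$ are positive integers. In a group, $[x,y]=xyx^{-1}y^{-1}$.

Choose lifts $t_1,\dots,t_m$ of the standard basis and put $\sigma(a)=t_1^{a_1}\cdots t_m^{a_m}$. Fix a finite symmetric set $T\subset U$ which contains all commutators $[t_i^{\pm1},t_j^{\pm1}]$ and such that $S=T\cup\{t_i^{\pm1}\}$ generates $G$. Lengths in $G$ refer to $S$. Put
$$
T_r=\{\sigma(a)\theta\sigma(a)^{-1}: a\in B_r,\ \theta\in T\}.
$$
For an element of $T_r$ we fix one such expression and call $a$ its \emph{location}. The next notion is a variant of one in \cite{EF}.

\begin{defn}[Obtainable sets]
The set $\Ob(r,n)\subset G$ consists of the values of the words in $S$ of length at most $n$, all of whose prefixes have height in $B_r$.
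\end{defn}

\begin{claim}\label{cl:normal}
Each $g\in\Ob(r,n)$ equals $u\,\sigma(\rho(g))$, where $u$ is a product of at most $mrn$ elements of $T_r$.
\end{claim}

\begin{proof}
The element $g\sigma(\rho(g))^{-1}$ is a product of at most $n$ factors $\sigma(a)s\,\sigma(a+\rho(s))^{-1}$, with $a\in B_r$ and $s\in S$. If $s\in T$, the factor lies in $T_r$. If $s=t_i^{\pm1}$, move $s$ to its place in $\sigma(a)$, across at most $mr$ letters $x$. Each exchange produces on the left a conjugate of $[x,s]$ by a prefix of $\sigma(a)$, and this conjugate lies in $T_r$.
\end{proof}

Now let a group with a finite symmetric generating set $S$ act on the right on a standard probability space $(Y,\nu)$, preserving $\nu$. A \emph{cocycle} is a family of square integrable functions $y\mapsto b_y(g)\in\R^d$ such that $b_y(gg')=b_y(g)+b_{yg}(g')$. Cocycles form a Hilbert space with the norm
$$
\|b\|^2=\frac1{|S|}\sum_{s\in S}\int\|b_y(s)\|_2^2\,d\nu(y).
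$$
An \emph{almost coboundary} is a limit of cocycles $\psi(yg)-\psi(y)$, $\psi\in L^2$. A cocycle is \emph{harmonic} if $\sum_{s\in S}b_y(s)=0$ almost everywhere. The harmonic cocycles form the orthogonal complement of the almost coboundaries (Guichardet; see \cite[Section 2]{EO}). Both classes are preserved under multiplication by bounded invariant functions.

\begin{defn}[Stationary maps]
A \emph{stationary map} of $G$ consists of an action of $G$ on $(Y,\nu)$ as above and a measurable family $\varphi_y:G\to G$ with
$$
\varphi_y(gg')=\varphi_y(g)\varphi_{yg}(g').
$$
We require that, for some integer $\kappa\ge1$, all elements $\varphi_y(s)$, $s\in S$, have length at most $\kappa$, and all fibres of $\varphi_y$ have at most $\kappa$ points. The \emph{second height} is the cocycle $\zeta_y=\rho\circ\varphi_y$.
\end{defn}

For a word $w\in S^n$ let $w_k$ be its prefix of length $k$. Let $Z_n(y,w):[0,1]\to\R^{2m}$ be the piecewise linear path with value $n^{-1/2}(\rho(w_k),\zeta_y(w_k))$ at time $k/n$. We write $\E_w$ for the average over $S^n$.

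\begin{defn}[Independent heights]\label{def:indep}
A stationary map has \emph{independent heights} if there is a centered Brownian motion $W$ in $\R^{2m}$, with non-singular covariance, such that
$$
\E_w\,\Theta(Z_n(y,w))\longrightarrow\E\,\Theta(W)\quad\text{in } L^1(\nu)
$$
for every bounded Lipschitz function $\Theta$ on $C([0,1],\R^{2m})$.
\end{defn}

\section{Examples}

\begin{exa}[Metabelian groups]
Theorem A applies to $\Z\wr\Z^d$ and $\Z/p\Z\wr\Z^d$, to free metabelian groups, and to Baumslag's groups over $\Z$ or over $\Z/p\Z$. Property $\HFD$ passes to quotients, so any of these groups which maps onto $\Z\wr\Z$ is out of reach of Shalom's criterion.
\end{exa}

\begin{exa}[Groups of larger derived length]
Let $G$ be generated by the elementary matrices $I+E_{i,i+1}$ of size $n\ge3$ and by the diagonal matrices whose entries are powers of a transcendental number. Its unipotent subgroup is torsion-free nilpotent of infinite rank. This group maps onto $\Z\wr\Z$, and Theorem A applies to it. The theorem also applies to $N\wr\Z^d$, for every finitely generated torsion-free nilpotent group $N$.
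\end{exa}

\begin{exa}[Dihedral lamps]\label{ex:dihedral}
Let $\Gamma$ be infinite and finitely generated. By the observation of \cite{dyubina}, $\Z\wr\Gamma$ and $D_\infty\wr\Gamma$ have isomorphic Cayley graphs.

Let $N$ be a normal subgroup of finite index in $D_\infty\wr\Gamma$. It contains a product of two reflections at distinct sites, and after conjugation one of the sites can be prescribed. This product inverts the translations at that site. Hence every homomorphism $N\to\Z$ vanishes on $N\cap\bigoplus_\Gamma D_\infty$.

For $\Gamma=\Z$ we get a group which is quasi-isometric to $\Z\wr\Z$ but, unlike it, does not virtually map onto $\Z^2$. If $\Gamma$ is the Grigorchuk torsion group, then $\Z\wr\Gamma$ is amenable and maps onto $\Z$, while $D_\infty\wr\Gamma$ is not virtually indicable. So the assumption on $U$ in Theorem A cannot be replaced by amenability.
\end{exa}

\section{Stationary maps with independent heights}

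In this section we prove the first claim of Theorem C.

\begin{thm}\label{thm:exist}
Suppose that $G$ is amenable and quasi-isometric to a finitely generated group $H$ which is not virtually indicable. Then $G$ admits a stationary map with independent heights.
\end{thm}

We begin with the coupling, which is a version of the one in \cite{shalom}. Consider the quasi-isometries $f:H\to G$ with $f(e)=e$ and with fixed, sufficiently large, constants. They form a non-empty compact space, on which $H$ acts by $(fh)(k)=f(h)^{-1}f(hk)$. Since $H$ is amenable, there is an invariant probability measure. Attach independent uniform labels from $[0,1]$ to the elements of $H$, and pass to an ergodic component on which the labels are distinct. We obtain an ergodic $H$-space $(X,\mu)$ and quasi-isometries $f_x$ with $f_x(hk)=f_x(h)f_{xh}(k)$.

For $g\in G$ let $n_x(g)$ be the element $h$ for which $f_x(h)$ is closest to $g$, ties being broken by the least label. Then
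$$
n_{xh}(f_x(h)^{-1}g)=h^{-1}n_x(g).
$$
On $\Omega=X\times X\times G$, with the measure $\mu\times\mu\times\text{counting}$, we have commuting measure preserving actions
$$
(x,x',g)\gamma=(x,x',g\gamma),\qquad (x,x',g)h=(xh,x'h,f_x(h)^{-1}g)
$$
of $G$ and of $H$. The set $Y=\{(x,x',g):n_x(g)=e\}$ is a fundamental domain for $H$. The coordinate $g$ is bounded on $Y$, so $Y$ has finite measure. Let $\nu$ be the normalized measure. The group $G$ acts on $Y\cong\Omega/H$, preserving $\nu$. For $y=(x,x',g)$ and $\gamma\in G$ put $h=n_x(g\gamma)$. Then
\begin{equation}\label{eq:action}
y\gamma=(xh,x'h,f_x(h)^{-1}g\gamma),\qquad\text{and we define}\qquad \varphi_y(\gamma)=f_{x'}(h).
\end{equation}
The cocycle identity follows from the identities for $n_x$ and $f_{x'}$. The maps $\varphi_y$ are quasi-isometries with uniform constants, so $\varphi$ is a stationary map.

Let $b_x(h)=\rho(f_x(h))$, a cocycle of $H$ over $X$. Fix a finite symmetric generating set $S_H$ of $H$, let $b^0$ be the harmonic part of $b$, and put
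$$
\Sigma_0=\frac1{|S_H|}\sum_{s\in S_H}\int b^0_x(s)\,b^0_x(s)^{\mathsf T}\,d\mu(x).
$$

\begin{claim}\label{cl:sigma}
The matrix $\Sigma_0$ is positive definite.
\end{claim}

\begin{proof}
If $\Sigma_0\alpha=0$, then $\langle\alpha,b\rangle$ is an almost coboundary over $X$. The projection $y\mapsto x$ sends $\nu$ to a measure of bounded density, and for fixed $\gamma$ the element $h$ in \eqref{eq:action} takes finitely many values. Hence $(y,\gamma)\mapsto\langle\alpha,b_x(h)\rangle$ is an almost coboundary over $Y$. By \eqref{eq:action} it differs from $\langle\alpha,\rho(\gamma)\rangle$ by the coboundary of the bounded function $\langle\alpha,\rho(g)\rangle$. Integration over $Y$ gives $\langle\alpha,\rho(\gamma)\rangle=0$ for all $\gamma$, so $\alpha=0$.
\end{proof}

\begin{claim}\label{cl:mixing}
Let $u,v\in L^2(X)$ be coordinates of values of $b^0$. Then $u(x)v(x')$ is orthogonal to all $H$-invariant functions in $L^2(X\times X)$.
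\end{claim}

\begin{proof}
Project a coordinate of $b^0$ to a finite-dimensional invariant subspace of $L^2(X)$. The result is a harmonic cocycle. If it is not zero, then it is not a coboundary, so the associated affine action has no fixed point and its image is infinite. This image is a finitely generated amenable linear group. By the Tits alternative \cite{tits} it is virtually solvable, hence virtually indicable. Then so is $H$, a contradiction.

Thus $u$ and $v$ are orthogonal to all finite-dimensional invariant subspaces. An invariant function in $L^2(X\times X)$ is the kernel of a compact operator $A$ commuting with $H$. The eigenspaces of $A^*A$ with non-zero eigenvalues are finite-dimensional and invariant. Hence $Av=0$.
\end{proof}

\begin{lem}\label{lem:linind}
Let $\alpha,\beta:Y\to\R^m$ be bounded and $G$-invariant. If $\langle\alpha,\rho\rangle+\langle\beta,\zeta\rangle$ is an almost coboundary, then $\alpha=\beta=0$ almost everywhere.
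\end{lem}

\begin{proof}
The functions $\alpha,\beta$ lift to $(G\times H)$-invariant functions on $\Omega$. So we may view them as $H$-invariant functions of $z=(x,x')\in X\times X$.

Let $\iota(z)\in Y$ represent the $H$-orbit of $(z,e)$. Since $n_x(e)$ takes finitely many values, $\iota$ sends $\mu\times\mu$ to a measure of bounded density. From the definitions,
$$
\iota(zh)=\iota(z)f_x(h),\qquad \zeta_{\iota(z)}(f_x(h))=b_{x'}(h)+\chi(zh)-\chi(z),
$$
where $\chi(z)=b_{x'}(n_x(e))$ is bounded. For fixed $h$ the element $f_x(h)$ takes finitely many values. Pulling back by $\iota$, we see that $\langle\alpha,b_x\rangle+\langle\beta,b_{x'}\rangle$ is an almost coboundary of $H$ over $X\times X$.

Its harmonic part $\langle\alpha,b^0_x\rangle+\langle\beta,b^0_{x'}\rangle$ is therefore zero. Expand the squared norm of this cocycle. The mixed terms vanish by Claim \ref{cl:mixing}, since the functions $\alpha_i\beta_j$ are invariant. By ergodicity of $\mu$, the functions $\int\alpha_i\alpha_j\,d\mu(x')$ and $\int\beta_i\beta_j\,d\mu(x)$ are constant. We obtain
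$$
\int\big(\langle\Sigma_0\alpha,\alpha\rangle+\langle\Sigma_0\beta,\beta\rangle\big)\,d\mu\,d\mu=0,
$$
and Claim \ref{cl:sigma} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $M$ be the harmonic part of the cocycle $(\rho,\zeta)$ over $Y$. Let $\Sigma(y)$ be the conditional expectation of $|S|^{-1}\sum_sM_y(s)M_y(s)^{\mathsf T}$ with respect to the invariant sets. If $\Sigma$ were singular on a set of positive measure, a measurable choice of a unit vector $(\alpha,\beta)$ in its kernel, extended by zero, would contradict Lemma \ref{lem:linind}.

A sequence of coboundaries converging to $(\rho,\zeta)-M$ has a subsequence which converges on almost every ergodic component. So there is an ergodic component on which $M$ is the harmonic part of $(\rho,\zeta)$ and has non-singular covariance. On this component the heights are independent, by Lemma \ref{lem:clt} of the Appendix.
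\end{proof}

\section{Cautiousness of the second height}

The theorem of this section holds for any kernel $U$. It takes short elements of $U$, inserted at prescribed heights in a large box. With probability which is only exponentially small in their number, their product lies in a set no larger, up to a constant factor, than an obtainable set for a small box. The price is that we control the heights of the conjugating elements, but not the elements themselves.

\begin{thm}\label{thm:cautious}
Suppose that $G$ admits a stationary map with independent heights. For every $q\ge1$ there is $K$, and for every $L$ there is $C\ge1$, such that the following holds for all sufficiently large $r$.

Let $k\ge1$. For $i\le k$ and $l\le q$, let $a_{il}\in B_{Lr}$ be given points and let $u_{il}$ be random elements of $U$ of length at most $r$, with any joint law. Then there exist the following non-random objects:
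\begin{itemize}
\item a set $J\subset\{1,\dots,k\}$ with $|J|\ge k/2$, and signs $\varepsilon_i=\pm1$, $i\in J$;
\item elements $g_{il}\in\Ob(3Lr,Ckr^2)$ with $\rho(g_{il})=a_{il}$, $i\in J$;
\item a set $F\subset G$ with $|F|\le\kappa\,|\Ob(Kr,Ckr^2)|$;
\end{itemize}
such that
\begin{equation}\label{eq:product}
\PP\Big[\prod_{i\in J}\Big(\prod_{l=1}^q g_{il}u_{il}g_{il}^{-1}\Big)^{\varepsilon_i}\in F\Big]\ge e^{-Ck}.
\end{equation}
The products are taken in increasing order of the indices.
\end{thm}

\begin{rem}
It is essential that $K$ does not depend on $L$. We will need no information about the dependence of $C$ on $L$.
\end{rem}

Choose $0<\delta<1$ and an integer $K_0$ such that
\begin{equation}\label{eq:constants}
2m\delta(q+1)+qm\kappa(4m+1)/K_0\le1/4.
\end{equation}
Our state space is $\Xi=Y\times B_r\times B_{K_0r}$, with the product $\pi$ of $\nu$ and the uniform measures. In a state $(y,o,z)$, the coordinate $o$ records the deviation of the first height from a prescribed route, and $z$ records the second height. The \emph{move} by a word $w$ with \emph{target} $v\in\Z^m$ is the map
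$$
(y,o,z)\mapsto\big(yw,\ o+\rho(w)-rv,\ z+\zeta_y(w)\big),
$$
defined when the result lies in $\Xi$. It is a partial bijection preserving $\pi$. Its inverse is the move by $w^{-1}$ with target $-v$.

Call a sub-Markov kernel $Q$ on $\Xi$ \emph{balanced} if its adjoint with respect to $\pi$ is also sub-Markov. Its \emph{loss} is $1-\int Q\mathbf 1\,d\pi$. A balanced kernel sends measures dominated by $\pi$ to measures dominated by $\pi$. So a product of balanced kernels is balanced, and its loss is at most the sum of the losses.

\begin{lem}[Transport]\label{lem:transport}
For every $v\in\Z^m$ there is $p_v>0$ such that, for all large $r$, there is a balanced kernel of loss at most $2m\delta$ with the following description. At $(y,o,z)$ it chooses $w\in S^{r^2}$, with density at most $1/p_v$ relative to the uniform law, and makes the move by $w$ with target $v$. The chosen word satisfies
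\begin{equation}\label{eq:tube}
|\rho(w_t)-tv/r|\le\delta r,\qquad|\zeta_y(w_t)|\le\delta r\qquad(0\le t\le r^2).
\end{equation}
\end{lem}

\begin{proof}
Put $n=r^2$ and
$$
\Theta(Z)=\max\Big(0,\,1-\delta^{-1}\sup_{t\in[0,1]}|Z(t)-(tv,0)|\Big),\qquad p_v=\E\,\Theta(W).
$$
Since $W$ is non-degenerate, it has full support among the paths starting at $0$. Thus $p_v>0$. Consider
$$
d^+(y)=p_v^{-1}\,\E_w\Theta(Z_n(y,w)),\qquad d^-(y)=p_v^{-1}\,\E_w\Theta(Z_n(yw^{-1},w)).
$$
The path $Z_n(yw^{-1},w)$ is obtained from $Z=Z_n(y,w^{-1})$ by the operation $Z\mapsto Z(1-\cdot)-Z(1)$. This operation is Lipschitz and preserves the law of $W$. By Definition \ref{def:indep}, both $d^+$ and $d^-$ tend to $1$ in $L^1(\nu)$.

Give the word $w$ the density
$$
\frac{\Theta(Z_n(y,w))}{p_v\max(1,d^+(y),d^-(yw))}
$$
if the move is defined, and density $0$ otherwise. The denominator makes the kernel balanced. Since $\Theta\le1$ and $d^\pm\to1$, the maximum causes a loss which tends to $0$. Where $\Theta>0$ we have \eqref{eq:tube}. Then each of the $2m$ coordinates of $(o,z)$ changes by at most $\delta r$, so the move is undefined for a proportion at most $m\delta$ of the pairs $(o,z)$.
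\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cautious}]
Take $r$ so large that Lemma \ref{lem:transport} applies to all $v\in B_{2L}$, and let $p$ be the least of the corresponding numbers $p_v$. Choose $v_{il}\in B_L$ with $|a_{il}-rv_{il}|\le r$, and put $v_{i0}=v_{i,q+1}=0$. Until the last step, fix the values of all $u_{il}$.

\emph{Rounds.} The \emph{insertion} of $u_{il}$ at a state $(y,o,z)$ is the move with target $0$ by
$$
\sigma(d)\,u_{il}\,\sigma(d)^{-1},\qquad d=a_{il}-rv_{il}-o\in B_{2r}.
$$
It does not change $o$, so it is a partial bijection preserving $\pi$. The word has length at most $(4m+1)r$. Hence $z$ changes by at most $\kappa(4m+1)r$, and the loss is at most $m\kappa(4m+1)/K_0$.

Let $Q_i$ consist of the transports with targets $v_{il}-v_{i,l-1}$, $l=1,\dots,q+1$, where $u_{il}$ is inserted after the $l$-th transport for $l\le q$. This kernel is balanced, and its loss is at most $1/4$ by \eqref{eq:constants}. Its adjoint $Q_i^*$ makes the inverse moves in the opposite order. The $i$-th \emph{round} is the kernel $\frac12(Q_i+Q_i^*)$, completed to a Markov kernel by staying in place. It is symmetric, so it preserves $\pi$.

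Start from a state $(y,o_0,z_0)$ of law $\pi$ and run the rounds $1,\dots,k$. Let $J$ be the set of rounds in which $Q_i$ or $Q_i^*$ was used, with $\varepsilon_i=1$ or $-1$ respectively. Each round is missing from $J$ with probability at most $1/4$. So $|J|\ge k/2$ with probability at least $1/2$.

\emph{The second height.} Let $g$ be the concatenation of all the words used. Its length is $O(kr^2)$. Between the moves, $z$ stays in $B_{K_0r}$. By \eqref{eq:tube} and the bound on the length of an insertion, $|\zeta_y|\le(2K_0+\kappa(4m+1))r$ on all prefixes of $g$. The images under $\varphi_y$ of two consecutive prefixes are at distance at most $\kappa$. Therefore, with $K=2K_0+\kappa(4m+2)$ and $C$ large enough,
$$
g\in F_y:=\varphi_y^{-1}\big(\Ob(Kr,Ckr^2)\big).
$$

\emph{The first height.} Let $\tau$ be the concatenation of the transport words alone. For $i\in J$ let $\tau_{il}$ be its part which precedes the insertion of $u_{il}^{\pm1}$. At that moment $o_0+\rho(\tau_{il})=rv_{il}+o$. Put
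$$
g_{il}=\sigma(o_0)\,\tau_{il}\,\sigma\big(a_{il}-o_0-\rho(\tau_{il})\big).
$$
Then $\rho(g_{il})=a_{il}$. By \eqref{eq:tube} the height along this word is at most $(L+2)r$, so $g_{il}\in\Ob(3Lr,Ckr^2)$. Moving the transport words of $g$ to the right, we find that the product in \eqref{eq:product} equals $\sigma(o_0)\,g\,\tau^{-1}\sigma(o_0)^{-1}$. Hence it belongs to
$$
F=\sigma(o_0)\,F_y\,\tau^{-1}\sigma(o_0)^{-1}.
$$

\emph{Freezing the transports.} A \emph{record} consists of the initial state and, for each round, a status ($1$, $-1$ or ``stay'') and $q+1$ words in $S^{r^2}$. For a round in which we stay, draw these words uniformly. The objects $J$, $\varepsilon_i$, $g_{il}$ and $F$ are functions of the record alone. Call a record \emph{admissible} if they satisfy the three listed requirements.

Let $\mathbf R$ be the law on records under which all entries are independent, the state has law $\pi$, and the other entries are uniform. This law does not depend on the $u_{il}$. The actual law of the record has density at most $(3p^{-q-1})^k$ with respect to $\mathbf R$. Thus, for every value of $(u_{il})$, with $\mathbf R$-probability at least $\frac12(3p^{-q-1})^{-k}$ the record is admissible and the product lies in $F$. For large $C$ this is at least $e^{-Ck}$. Now average over $(u_{il})$. By Fubini's theorem some admissible record satisfies \eqref{eq:product}.
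\end{proof}

\section{Nilpotent-by-abelian groups}

In this section $G$ has exponential growth, and $U$ is abelian or torsion-free nilpotent. We prove the second claim of Theorem C.

\begin{thm}\label{thm:nonexist}
Under these assumptions $G$ admits no stationary map with independent heights.
\end{thm}

\subsection{The span function}

For a finite subset $V$ of an abelian group, let $\Span(V,n)$ be the set of integer combinations of $V$ with coefficients of absolute value at most $n$. Expanding the coefficients in base $n\ge2$, we get
\begin{equation}\label{eq:digits}
\log|\Span(V,n^D)|\le D\log|\Span(V,n)|.
\end{equation}

If $U$ is abelian, put $c=1$ and $T^1_r=T_r$. Otherwise let $c$ be the nilpotency class of $U$. Let $\log:U\to\mathfrak u$ be the embedding into the rational Lie algebra of the Malcev completion, and let $T^j_r\subset\mathfrak u$ be the set of left-normed brackets of $j$ elements of $\log T_r$. In both cases put
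$$
\Phi_j(r)=\log|\Span(T_r^j,r)|,\qquad\Phi(r)=\sum_{j=1}^c\Phi_j(r).
$$
We will not need the precise order of growth of $\Phi$.

We use the Baker--Campbell--Hausdorff formula in Dynkin's form:
\begin{equation}\label{eq:bch}
\log(e^{X_1}\cdots e^{X_\ell})=\sum_{j=1}^c\ \sum_{i_1,\dots,i_j\le\ell}\gamma_{i_1\dots i_j}[X_{i_1},\dots,X_{i_j}].
\end{equation}
The rational number $\gamma_{i_1\dots i_j}$ depends only on the order pattern of the indices. So these numbers are bounded, and have a common denominator $N$, in terms of $c$ alone.

\begin{lem}[Upper bound]\label{lem:upper}
We have $\liminf\Phi(r)/r>0$. For every $D$ there is $A_D$ such that $\log|\Ob(r,r^D)|\le A_D\Phi(r)$ for all large $r$.
\end{lem}

\begin{proof}
Write $g\in\Ob(r,r^D)$ as $u\sigma(a)$, according to Claim \ref{cl:normal}, and let $r$ be large. In the abelian case $u\in\Span(T_r,r^{D+2})$. In the other case \eqref{eq:bch} gives $N\log u\in\sum_j\Span(T^j_r,r^{c(D+2)})$. By \eqref{eq:digits},
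$$
\log|\Ob(r,r^D)|\le c(D+2)\Phi(r)+m\log(2r+1).
$$
The set $\Ob(r,r)$ is the ball of radius $r$ in $G$. So exponential growth gives the first claim, and the second follows.
\end{proof}

For the lower bound we need an estimate which survives the loss of some of the rounds. A finite subset of an abelian group is \emph{d issociated} if its subset sums are distinct.

\begin{lem}[Weights]\label{lem:weights}
Let $\Lambda$ be dissociated and let $n$ be even. Let $\xi_\lambda$, $\lambda\in\Lambda$, be independent and uniform in $\{0,\dots,n-1\}$. For $\Lambda'\subset\Lambda$ put $X_{\Lambda'}=\sum_{\lambda\in\Lambda'}\xi_\lambda\lambda$, and let $P(\Lambda')$ be its set of values. There are weights $\omega_\lambda\ge0$, with sum $\omega$, such that
$$
\tfrac12\log|P(\Lambda)|\le\omega\le\log|P(\Lambda)|
$$
and, for every $\Lambda'\subset\Lambda$,
$$
\max_s\PP[X_{\Lambda'}=s]\le\exp\Big(-\frac12\sum_{\lambda\in\Lambda'}\omega_\lambda\Big).
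$$
\end{lem}

\begin{proof}
Conditioning on all $\lfloor\xi_\lambda/2\rfloor$ shows that $\PP[X_{\Lambda'}=s]\le2^{-|\Lambda'|}$. Next, translate the set of coefficient vectors with sum $s$ by one coefficient vector for each element of $P(\Lambda')$. These translates are disjoint subsets of $\{0,\dots,2n-1\}^{\Lambda'}$. So $\PP[X_{\Lambda'}=s]\le2^{|\Lambda'|}/|P(\Lambda')|$. Multiplying the two bounds,
$$
\PP[X_{\Lambda'}=s]\le|P(\Lambda')|^{-1/2}.
$$
In particular the entropy $\mathsf H(X_{\Lambda'})$ lies between $\frac12\log|P(\Lambda')|$ and $\log|P(\Lambda')|$, and every atom is at most $\exp(-\frac12\mathsf H(X_{\Lambda'}))$.

Order $\Lambda$, and let $\omega_\lambda$ be the increase of entropy when $\xi_\lambda\lambda$ is added to the sum of the preceding terms. Then $\omega=\mathsf H(X_\Lambda)$. For independent variables we have the standard inequality
$$
\mathsf H(X+X'+X'')-\mathsf H(X'+X'')\le \mathsf H(X+X')-\mathsf H(X'),
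$$
whose two sides are the mutual information of $X$ with $X+X'+X''$ and with $X+X'$. It gives $\mathsf H(X_{\Lambda'})\ge\sum_{\lambda\in\Lambda'}\omega_\lambda$.
\end{proof}

Changing the signs of some of the terms $\xi_\lambda\lambda$ only translates the law of $X_{\Lambda'}$, so the same bound on the atoms holds with arbitrary signs.

\subsection{Lower bounds}

Assume now that $G$ admits a stationary map with independent heights. In the next two proofs $L$ is fixed and $r$ is large. The constants in $O(\cdot)$ may depend on $L$, but constants denoted by $A$ do not. We let $n$ be the even integer with $\sqrt r\le n<\sqrt r+2$.

We will apply Theorem \ref{thm:cautious} with $k\le r^{mc+1}$ rounds. Then $Ckr^2\le r^{mc+4}$, and by Lemma \ref{lem:upper} the resulting set $F$ satisfies
\begin{equation}\label{eq:F}
\log|F|\le A\,\Phi(Kr).
\end{equation}

\begin{lem}[Abelian kernel]\label{lem:abelian}
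Let $U$ be abelian. There are $A$ and $K$ such that, for every $L$, we have $\Phi(Lr)\le A\,\Phi(Kr)$ for all large $r$.
\end{lem}

\begin{proof}
Take $K$ and $C$ from Theorem \ref{thm:cautious} with $q=1$, and put $\eta=16C$. Let $\Lambda$ be a maximal dissociated subset of $T_{Lr}$, with the weights of Lemma \ref{lem:weights}. By maximality, $T_{Lr}\subset\Span(\Lambda,1)$. So the elements of $\Span(T_{Lr},Lr)$ are combinations of $\Lambda$ with coefficients $O(r^{m+1})$. These coefficients lie in an interval of $n^{2m+4}$ consecutive integers. Expansion in base $n$ gives
\begin{equation}\label{eq:omega1}
\Phi(Lr)\le(2m+4)\log|P(\Lambda)|\le(4m+8)\,\omega.
\end{equation}
In particular $\omega\to\infty$ with $r$. Also $|\Lambda|\le3\omega$, since $|P(\Lambda)|\ge2^{|\Lambda|}$.

We group nearby elements of $\Lambda$, so that one trip serves many of them. Fix an integer $D\ge12\eta$. Divide $B_{Lr}$ into $O(1)$ sets of diameter at most $r/(4mD)$. Divide the elements of $\Lambda$ located in each of these sets into \emph{clusters} of $D$ elements, with at most one smaller cluster. The number of clusters is at most $|\Lambda|/D+O(1)\le\omega/(2\eta)$.

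Assign $\lfloor\omega'/\eta\rfloor$ rounds to a cluster of total weight $\omega'$. The number $k$ of rounds satisfies
$$
\omega/(2\eta)\le k\le\omega/\eta\le|\Lambda|\log n\le r^{m+1}.
$$
For a round $i$ assigned to the cluster $\Lambda_i$, let $a_i$ be the location of one element of $\Lambda_i$. Put
$$
u_i=\sigma(a_i)^{-1}\Big(\sum_{\lambda\in\Lambda_i}\xi_{i\lambda}\lambda\Big)\sigma(a_i),
$$
where all $\xi_{i\lambda}$ are independent and uniform in $\{0,\dots,n-1\}$. Since $U$ is abelian, conjugation on $U$ depends only on the height. Hence $u_i$ has length at most $D(r/(2D)+n)\le r$.

Apply Theorem \ref{thm:cautious}. The product in \eqref{eq:product} equals $\sum_{i\in J}\varepsilon_i\sum_{\lambda\in\Lambda_i}\xi_{i\lambda}\lambda$. The clusters which have a round in $J$ have total weight at least $\eta|J|\ge\omega/4$. Keep one such round for each of these clusters, and condition on all the other rounds. By Lemma \ref{lem:weights} every value of the product has probability at most $e^{-\omega/8}$. Therefore
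$$
e^{-\omega/16}\le e^{-Ck}\le|F|\,e^{-\omega/8},
$$
that is, $\omega\le16\log|F|$. It remains to use \eqref{eq:F} and \eqref{eq:omega1}.
\end{proof}

When $U$ is not abelian, the product does depend on the unknown conjugating elements. We remove them by taking finite differences.

\begin{lem}[Torsion-free nilpotent kernel]\label{lem:nilpotent}
Let $U$ be torsion-free nilpotent of class $c\ge2$. There are $A$ and $K$ such that, for every $j\le c$ and every $L$, we have for all large $r$
$$
\Phi_j(Lr)\le A\Big(\Phi(Kr)+\sum_{j'>j}\Phi_{j'}(3Lr)\Big).
$$
\end{lem}

\begin{proof}
Since $\Phi$ is non-decreasing, it is enough to find $A$ and $K$ for each $j$. Let $q$ be the number of letters in the left-normed group commutator of $j$ variables. Take $K$ and $C$ from Theorem \ref{thm:cautious}, and put $\eta=2^{j+5}C$. Choose an integer $h$ with
$$
\log h\ge4\eta,\qquad 2(j/h)^{1/4}\le\tfrac12e^{-2^jC},
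$$
and put $R=(h^j)!$. These numbers do not depend on $r$.

\emph{Choice of the rounds.} Let $\Lambda\subset T^j_{Lr}$ be maximal among the subsets which satisfy no non-trivial integer relation with coefficients of absolute value at most $h$. It is dissociated, and we give it the weights of Lemma \ref{lem:weights}. By maximality, $h!\,T^j_{Lr}\subset\Span(\Lambda,h\cdot h!)$. Multiplication by $h!$ is injective on $\mathfrak u$, and $|T^j_{Lr}|=O(r^{mj})$. As in \eqref{eq:omega1} we obtain
\begin{equation}\label{eq:omega2}
\Phi_j(Lr)\le(4mj+8)\,\omega.
\end{equation}
We may assume that $\Lambda$ is non-empty. Since $n>h$, we have $|P(\Lambda)|\ge h^{|\Lambda|}$, and so $|\Lambda|\le\omega/(2\eta)$. Assign $\lfloor\omega_\lambda/\eta\rfloor$ rounds to each $\lambda$. Their number satisfies
$$
\omega/(2\eta)\le k\le\omega/\eta\le r^{mc+1}.
$$

Suppose that round $i$ is assigned to $\lambda_i=[\log s_{i1},\dots,\log s_{ij}]$, where $s_{il}\in T_{Lr}$. Take independent exponents $x_{il}$, uniform in $\{0,\dots,h-1\}$ for $l<j$ and in $\{0,\dots,Rn-1\}$ for $l=j$. Write out the group commutator
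\begin{equation}\label{eq:commutator}
[s_{i1}^{x_{i1}},\dots,s_{ij}^{x_{ij}}]
\end{equation}
as a product of $q$ letters $\sigma(a)\theta^{\pm x}\sigma(a)^{-1}$. The points $a$ and the elements $\theta^{\pm x}$, which have length at most $r$, are the data of round $i$.

Apply Theorem \ref{thm:cautious}. Write $f(x_1,\dots,x_j)\in U$ for the product in \eqref{eq:product}, where $x_l=(x_{il})_{i\le k}$. By Claim \ref{cl:normal}, each conjugating element has the form $v\sigma(a)$, where $v$ is a product of $O(kr^3)$ elements of $T_{3Lr}$. Thus $f$ is obtained from the product of the commutators \eqref{eq:commutator}, $i\in J$, raised to the powers $\varepsilon_i$, by inserting non-random letters from $T_{3Lr}$. The total number of letters is $O(k^2r^3)$.

\emph{Finite differences.} Let $x'_l$ be independent copies of the vectors $x_l$. For $I\subset\{1,\dots,j\}$ let $f_I$ be the value of $f$ with $x_l$ replaced by $x_l'$ for all $l\in I$. Applying the Cauchy--Schwarz inequality once for each $l$, as for the Gowers box norm, we get from \eqref{eq:product}
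\begin{equation}\label{eq:cube}
\PP[f_I\in F\text{ for all }I]\ge e^{-2^jCk}.
\end{equation}

Expand $\sum_I(-1)^{|I|}\log f_I$ by \eqref{eq:bch}. A bracket cancels unless it involves an exponent from each of the $j$ vectors. So all brackets of length less than $j$ cancel, and so do the brackets of length $j$ which contain an inserted letter. The contribution of length $j$ is therefore the same as without the inserted letters. For the product of the commutators alone, the part of degree $j$ of the logarithm is $\sum_{i\in J}\varepsilon_ix_{i1}\cdots x_{ij}\lambda_i$. Consequently
$$
\sum_I(-1)^{|I|}\log f_I=V+V',\qquad V=\sum_{i\in J}\varepsilon_id_i(x_{ij}-x'_{ij})\lambda_i,
$$
where $d_i=\prod_{l<j}(x_{il}-x'_{il})$ and $V'$ collects the brackets of length greater than $j$. In view of the bounds on the exponents and on the number of letters,
$$
NV'\in\sum_{j'>j}\Span(T^{j'}_{3Lr},r^D),
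$$
where $D$ depends only on $m$ and $c$. So on the event in \eqref{eq:cube} the element $V$ belongs to a non-random set $F'$ with
\begin{equation}\label{eq:Fprime}
\log|F'|\le2^j\log|F|+D\sum_{j'>j}\Phi_{j'}(3Lr).
\end{equation}

\emph{The atoms of $V$.} The integers $d_i$ are independent, and each vanishes with probability at most $j/h$. The probability that at least $k/4$ of them vanish is at most
$$
2^k(j/h)^{k/4}\le\tfrac12e^{-2^jCk}.
$$
Condition on values of the $d_i$ outside this event. At least $k/4$ rounds in $J$ have $d_i\ne0$. They are assigned to a set $\Lambda'$ of weight at least $\eta k/4\ge\omega/8$. Keep $x_{ij}$ for one such round for each $\lambda\in\Lambda'$, and condition on all the other variables.

For a round which we keep, $|d_i|$ divides $R$. Hence we can write
$$
x_{ij}=\alpha_i+\frac R{|d_i|}(\xi_i+n\beta_i),
$$
where $\alpha_i,\xi_i,\beta_i$ are independent uniform integers in $[0,R/|d_i|)$, $[0,n)$ and $[0,|d_i|)$ respectively. Condition also on all $\alpha_i$ and $\beta_i$. Then $V$ is a constant plus $R\sum\pm\xi_i\lambda_i$. Since $\mathfrak u$ is torsion-free, Lemma \ref{lem:weights} bounds its atoms by $e^{-\omega/16}$.

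Together with \eqref{eq:cube} this gives $\frac12e^{-2^jCk}\le|F'|\,e^{-\omega/16}$. By the choice of $\eta$ we have $2^jCk\le\omega/32$. Hence $\omega\le32\log(2|F'|)$, and the lemma follows from \eqref{eq:F}, \eqref{eq:omega2} and \eqref{eq:Fprime}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:nonexist}]
Suppose that such a map exists. Use Lemma \ref{lem:abelian} if $U$ is abelian. Otherwise use Lemma \ref{lem:nilpotent} and descending induction on $j$, for all $L$ simultaneously. In both cases we get $A$ and $K$ such that, for every $L$ and all large $r$,
$$
\Phi(Lr)\le A\,\Phi(Kr).
$$
Take an integer $t>\max(A,1)$ and $L=tK$. For a sufficiently large fixed $r$ we obtain $\Phi(t^iKr)\le A^i\Phi(Kr)$ for all $i$. So $\liminf\Phi(r)/r=0$, which contradicts Lemma \ref{lem:upper}.
\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $G=G_0$. Let $H$ be quasi-isometric to $G$. By the theorems of Milnor and Wolf \cite{milnor,wolf}, the solvable group $G$ has polynomial or exponential growth. In the first case $H$ is infinite and virtually nilpotent \cite{gromov}, hence virtually indicable. In the second case $G$ is not nilpotent, so $m\ge1$. Then $H$ is virtually indicable by Theorems \ref{thm:exist} and \ref{thm:nonexist}.
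\end{proof}

\begin{proof}[Proof of Corollary B]
If $G$ is metabelian, take $U=[G,G]$. If $G$ is amenable and linear in characteristic $0$, then by the theorems of Tits and of Kolchin and Malcev it has a finite index subgroup which is triangular over the algebraic closure of the field. Take for $U$ the unipotent part of this subgroup; it is torsion-free and nilpotent. In both cases the quotient by $U$ is finitely generated abelian, and it becomes free abelian after passing to a finite index subgroup. So Theorem A applies. Finally, a virtually indicable group has an element of infinite order and a proper normal subgroup of finite index.
\end{proof}

\appendix

\section{The invariance principle for cocycles}

The following statement is a case of the invariance principle for reversible chains of \cite{KV,DFGW}. We include a proof in our notation.

\begin{lem}\label{lem:clt}
Let the action of $G$ on $(Y,\nu)$ be ergodic. Let $b$ be a cocycle with harmonic part $M$, and put $\Sigma=|S|^{-1}\sum_s\int M_y(s)M_y(s)^{\mathsf T}d\nu$. Let $Z^b_n(y,w)$ be the path which interpolates the values $n^{-1/2}b_y(w_k)$, and let $W$ be the centered Brownian motion with covariance $\Sigma$. Then $\E_w\Theta(Z^b_n(y,w))\to\E\,\Theta(W)$ in $L^1(\nu)$, for every bounded Lipschitz $\Theta$.
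\end{lem}

\begin{proof}
Let $y$ have law $\nu$, let $s_1,s_2,\dots$ be independent uniform letters, and put $y_k=yw_k$. The chain $(y_k)$ is stationary and ergodic.

For almost every $y$, the sequence $M_y(w_k)$ is a martingale. By the ergodic theorem, the averages of its conditional covariances tend almost surely to $\Sigma$. The same theorem, applied to the conditional second moments of the increments exceeding a large constant, gives the Lindeberg condition. These are the two hypotheses of the functional central limit theorem for martingales \cite{helland}. So $Z^M_n(y,\cdot)$ converges in law to $W$ for almost every $y$.

It remains to show that every almost coboundary $b'$ satisfies $\E\max_{k\le n}|b'_y(w_k)|^2=o(n)$, where the expectation includes $y$. For the coboundary of $\psi\in L^2$ this holds because the variables $|\psi(y_k)|^2$ are identically distributed and integrable. By approximation, it is enough to prove for every cocycle $b'$ that
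$$
\E\max_{k\le n}|b'_y(w_k)|^2\le \mathrm{Const}\cdot n\,\|b'\|^2.
$$
We use the forward and backward martingales of Lyons and Zheng \cite{LZ}. Put $d(y)=|S|^{-1}\sum_sb'_y(s)$ and $D_k=b'_{y_{k-1}}(s_k)$. The variables $A_k=D_k-d(y_{k-1})$ are martingale differences. The tuple $(y_n,s_n^{-1},\dots,s_1^{-1})$ has the same law as $(y,s_1,\dots,s_n)$. So the variables $A'_k=-D_k-d(y_k)$ are martingale differences in reversed time. We have
$$
2b'_y(w_k)=\sum_{i\le k}(A_i-A_i')+d(y_0)-d(y_k).
$$
Doob's inequality bounds the two sums, and $\E\max_{k\le n}|d(y_k)|^2\le(n+1)\|b'\|^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGT} O. Bensaid, A. Genevois and R. Tessera, \emph{Coarse separation and large-scale geometry of wreath products}, preprint, 2024.

\bibitem{BZ} J. Brieussel and T. Zheng, \emph{Shalom's property $H_{\mathrm{FD}}$ and extensions by $\mathbb Z$ of locally finite groups}, Israel J. Math. 230 (2019); arXiv:1706.00707.

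\bibitem{CT} Y. Cornulier and R. Tessera, \emph{On the vanishing of reduced $1$-cohomology for Banach representations}, Ann. Inst. Fourier 70 (2020); arXiv:1711.05566.

\bibitem{DFGW} A. De Masi, P. A. Ferrari, S. Goldstein and W. D. Wick, \emph{An invariance principle for reversible Markov processes. Applications to random motions in random environments}, J. Statist. Phys. 55 (1989).

\bibitem{dyubina} A. Dyubina (Erschler), \emph{Instability of the virtual solvability and the property of being virtually torsion-free for quasi-isometric groups}, Internat. Math. Res. Notices (2000).

\bibitem{erschler} A. Erschler, \emph{Liouville property for groups and manifolds}, Invent. Math. 155 (2004).

\bibitem{EF} A. Erschler and J. Frisch, \emph{Poisson boundary of group extensions} (also titled \emph{Poisson boundary of nilpotent-by-abelian groups}), arXiv:2206.11111.

\bibitem{EM} A. Erschler and I. Mitrofanov, \emph{Finite dimensional amenable groups}, arXiv:2508.20296.

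\bibitem{EO} A. Erschler and N. Ozawa, \emph{Finite-dimensional representations constructed from random walks}, Comment. Math. Helv. 93 (2018); arXiv:1609.08585.

\bibitem{EFW} A. Eskin, D. Fisher and K. Whyte, \emph{Coarse differentiation of quasi-isometries I, II}, Ann. of Math. 176 (2012) and 177 (2013).

\bibitem{FM} B. Farb and L. Mosher, \emph{On the asymptotic geometry of abelian-by-cyclic groups}, Acta Math. 184 (2000).

\bibitem{GT} A. Genevois and R. Tessera, \emph{Asymptotic geometry of lamplighters over one-ended groups}, Invent. Math. 238 (2024).

\bibitem{gromov} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981).

\bibitem{helland} I. S. Helland, \emph{Central limit theorems for martingales with discrete or continuous time}, Scand. J. Statist. 9 (1982).

\bibitem{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986).

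\bibitem{LZ} T. J. Lyons and W. A. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).

\bibitem{milnor} J. Milnor, \emph{Growth of finitely generated solvable groups}, J. Differential Geom. 2 (1968).

\bibitem{openai} OpenAI, \emph{Quasi-isometric recognition of virtually polycyclic groups}, preprint, September 2026, github.com/openai/math.

\bibitem{ozawa} N. Ozawa, \emph{A functional analysis proof of Gromov's polynomial growth theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018); arXiv:1510.04223.

\bibitem{shalom} Y. Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. 192 (2004).

\bibitem{tits} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\bibitem{wolf} J. A. Wolf, \emph{Growth of finitely generated solvable groups and curvature of Riemannian manifolds}, J. Differential Geom. 2 (1968).

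\end{thebibliography}

\end{document}
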